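# Unique group measure space decompositions for Bernoulli extensions, and W\*-superrigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a non-amenable countable group that lacks the Haagerup property, or lacks Ozawa's property (S), or is weakly amenable. We prove that the product of any ergodic probability measure preserving action of Γ with any nontrivial Bernoulli shift gives a II₁ factor with a unique group measure space Cartan subalgebra. No ICC or normality assumption is needed. For all these groups, orbit equivalence superrigidity of a Bernoulli shift therefore implies W\*-superrigidity. This extends the W\*-superrigidity theorems for Bernoulli shifts of Ioana, Ioana–Popa–Vaes and Drimbe.

## 1. Introduction

Groups are countable, and actions on standard probability spaces preserve the measure. A Cartan subalgebra $C$ of a II₁ factor $N$ is a *group measure space Cartan subalgebra* if $N=C\rtimes\Lambda$ for a free ergodic action of some group $\Lambda$. A free ergodic action is *W\*-superrigid* if every free ergodic action with an isomorphic crossed product is conjugate to it. It is *OE-superrigid* if every free ergodic action orbit equivalent to it is conjugate to it.

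### Previous results

Bernoulli shifts $\Gamma\curvearrowright X_0^\Gamma$ are known to be W\*-superrigid when $\Gamma$ is ICC and one of the following holds.

* $\Gamma$ has an infinite normal, or almost normal, subgroup with relative property (T) (Ioana [Io1]).
* $\Gamma$ has an infinite normal subgroup with non-amenable centralizer (Ioana–Popa–Vaes [IPV]; chains of almost normal subgroups are also allowed there).
* $\Gamma$ is non-amenable and measure equivalent to a product of two infinite groups (Drimbe [Dr]).

There are versions for Gaussian actions (Boutonnet [Bo]) and for coinduced actions [Dr].

A second line of work proves uniqueness of Cartan subalgebras, or of group measure space Cartan subalgebras, for arbitrary actions. It assumes a negative curvature or cohomological property of the group, such as a splitting, an unbounded cocycle, or bi-exactness together with weak amenability; see [PV1, CP, Va, PV2, PV3, Io3]. Popa conjectures that every Bernoulli shift of every non-amenable group gives a factor with a unique Cartan subalgebra [Po5].

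### New results

A group $\Gamma$ has *property (S)* if there is a map $\nu:\Gamma\to\operatorname{Prob}(\Gamma)$ such that
$$\lim_{k\to\infty}\|\nu(gkh)-g\nu(k)\|_1=0\qquad(g,h\in\Gamma).$$
Bi-exact means exact with property (S). Let $\mathcal C$ be the class of non-amenable groups satisfying **at least one** of the following:

1. $\Gamma$ does not have the Haagerup property;
2. $\Gamma$ does not have property (S);
3. $\Gamma$ is weakly amenable.

For example, $\mathcal C$ contains every group that merely *contains* an infinite subgroup with relative property (T) or with non-amenable centralizer. It also contains every non-amenable inner amenable group (Section 6).

Write $D_n\subset M_n(\mathbb C)$ for the diagonal matrices.

**Theorem A.** *Let $\Gamma\in\mathcal C$, let $\Gamma\curvearrowright Z$ be any ergodic action, possibly on one point, and let $(X_0,\mu_0)$ be a nontrivial probability space. Put*
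$$A=L^\infty(Z\times X_0^\Gamma),\qquad M=A\rtimes\Gamma .$$
*Then $A$ is the unique group measure space Cartan subalgebra of $M$, up to unitary conjugacy. More generally, for every nonzero projection $p\in A\otimes D_n$, every group measure space Cartan subalgebra of $p(M\otimes M_n(\mathbb C))p$ is unitarily conjugate to $(A\otimes D_n)p$.*

Isomorphism of Cartan inclusions amounts to orbit equivalence, so we obtain:

**Corollary B.** *An action as in Theorem A is W\*-superrigid if and only if it is OE-superrigid.*

An infinite subgroup $H<\Gamma$ is *wq-normal* if, for every subgroup $H\le K\lneq\Gamma$, there is $g\notin K$ with $gKg^{-1}\cap K$ infinite. Infinite normal and almost normal subgroups are wq-normal.

**Theorem C.** *Let $\Gamma$ be non-amenable, and assume one of the following.*

*(a) $\Gamma$ has an infinite wq-normal subgroup that has relative property (T) or has non-amenable centralizer.*

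*(b) $\Gamma$ is measure equivalent to a group that is inner amenable, or has an infinite normal subgroup with relative property (T), or is a product of two infinite groups.*

*Then a nontrivial Bernoulli shift $\Gamma\curvearrowright X$ is W\*-superrigid if and only if $\Gamma$ has no nontrivial finite normal subgroup.*

*In that case, put $M=L^\infty(X)\rtimes\Gamma$. Let $\Lambda\curvearrowright Y$ be free and ergodic, let $p\in M$ be a projection, and let $\Theta:L^\infty(Y)\rtimes\Lambda\to pMp$ be an isomorphism. Then $p=1$, and there are a unitary $u\in M$, an isomorphism $\delta:\Lambda\to\Gamma$ and a character $\chi$ of $\Lambda$ such that*
$$u\Theta(L^\infty(Y))u^*=L^\infty(X),\qquad u\Theta(v_s)u^*=\chi(s)u_{\delta(s)}\quad(s\in\Lambda).$$

Theorem C contains the three results on Bernoulli shifts listed above, and replaces their ICC hypothesis by a necessary and sufficient condition. It also applies to:

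* torsion-free property (T) groups with infinite center;
* all non-amenable inner amenable groups without nontrivial finite normal subgroups;
* all groups measure equivalent to $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ without nontrivial finite normal subgroups;
* mapping class groups of closed orientable surfaces of genus at least 3, where a Dehn twist generates a wq-normal subgroup with non-amenable centralizer.

Corollary B also upgrades Ding's OE-superrigidity theorem [Di, Theorem 1.4], for Bernoulli shifts of non-amenable, ICC, exact, non-properly proximal groups, to W\*-superrigidity. Those groups lie in $\mathcal C$ because non-amenable bi-exact groups are properly proximal [BIP].

We do not prove Popa's full conjecture. Theorem A concerns only group measure space Cartan subalgebras. It also leaves out the groups that have the Haagerup property and property (S) and are not weakly amenable, such as $(\mathbb Z/2)\wr\mathbb F_2$ [CSV, BO, Oz].

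### Method

The proofs in [Io1, IPV] first conjugate the image of $L\Gamma$ under a comultiplication into $L\Gamma\,\bar\otimes\,L\Gamma$. We avoid that step. The main estimate, Proposition 3.4, holds for every group. It says that if a Cartan subalgebra $B$ is not conjugate to $A$, then noise-stable families of weighted normalizers of $B$ have almost all their Fourier mass in a fixed finite set. From an exotic group measure space decomposition we then construct both the Haagerup property and property (S) for $\Gamma$.

Several ideas come from earlier work. The noise operator is the tensor length deformation of [Io2, IPV]. Lemma 3.2 is a quantitative relative of [Io1, Theorem 3.2], which builds on an idea of Peterson [Pe]. Proposition 3.4 replaces the clustering and height arguments of [Po2, Io1]. The comultiplication is from [PV1]. Failure of the Haagerup property is used as a source of rigidity in [Pe, CP].

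### Standard facts

We use the following results.

**(F1)** [Po1, Theorem A.1; Po2, I, Theorem 2.1 and Corollary 2.3]. If two Cartan subalgebras $A,B$ of a separable II₁ factor $M$ are not unitarily conjugate, there are unitaries $b_m\in B$ with $\|E_A(xb_my)\|_2\to0$ for all $x,y\in M$.

**(F2)** [PV3, Proposition 2.7]. A group $\Gamma$ has property (S) if and only if there are a representation $\pi$ weakly contained in the regular representation and a proper map $c:\Gamma\to H_\pi$ with
$$\sup_k\|c(gkh)-\pi(g)c(k)\|<\infty\qquad(g,h\in\Gamma).$$
This is the class $\mathcal{QH}_{\rm reg}$ of Chifan–Sinclair [CS]. In particular, property (S) passes to subgroups.

**(F3)** [PV3, Theorem 1.1]. If $\Gamma$ is non-amenable, weakly amenable and bi-exact, every free ergodic action of $\Gamma$ gives a factor with a unique Cartan subalgebra up to unitary conjugacy. Weakly amenable groups are exact [BO, Chapter 12].

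## 2. Noise

In Sections 2–5 we work in a slightly more general setting, which will take care of amplifications. Let $\Gamma$ be any infinite group and $I$ a nonempty countable $\Gamma$-set with finite stabilizers. Assume that $X_0$ is nontrivial and that the diagonal action on $Z\times X_0^I$ is free and ergodic. Put
$$A=L^\infty(Z\times X_0^I),\qquad M=A\rtimes\Gamma .$$
Note that $I$ is infinite, and that $\{g:gJ\cap J'\neq\emptyset\}$ is finite for all finite $J,J'\subset I$. Put $D_J=\{g:gJ\cap J\ne\emptyset\}$.

In any crossed product we denote the action by $\sigma$ and write
$$x=\sum_gx_gu_g,\qquad P_Fx=\sum_{g\in F}x_gu_g,\qquad \langle x,y\rangle=\tau(y^*x).$$

For $0<t<1$, equip $X_0^2$ with the measure
$$\lambda_t=(1-t)\operatorname{diag}_*\mu_0+t\,\mu_0\otimes\mu_0 .$$
Put $\tilde A=L^\infty(Z\times(X_0^2,\lambda_t)^I)$ and $\tilde M=\tilde A\rtimes\Gamma$. These algebras depend on $t$. We regard $M$ as a subalgebra of $\tilde M$ using the first coordinates. The second coordinates give another trace preserving embedding $\alpha_t:M\to\tilde M$, which fixes $L^\infty(Z)$ and every $u_g$.

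On $L^2(M)=L^2(Z)\otimes L^2(X_0)^{\otimes I}\otimes\ell^2\Gamma$, the map $\theta_t=E_M\circ\alpha_t$ equals $1\otimes T_t^{\otimes I}\otimes1$, where $T_tf=(1-t)f+t\int f$. Hence $0\le\theta_t\le\theta_s\le1$ for $s\le t$, and $\theta_t\to1$ strongly as $t\to0$. Define
$$d_t(x)=\|\alpha_t(x)-x\|_2 .$$
Since $d_t(x)^2=2\langle(1-\theta_t)x,x\rangle$, we have $d_s(x)\le d_t(x)$ for $s\le t$, and $d_t(x)\to0$ as $t\to 0$. We also have the transversality inequality (compare [Po4])
$$\|\alpha_t(x)-\theta_t(x)\|_2^2=\langle(1-\theta_t^2)x,x\rangle\ge\tfrac12d_t(x)^2.\tag{2.1}$$

For finite $J\subset I$, let $\tilde A_J$ consist of the functions that depend only on $Z$ and on the sites in $J$. Then $E_A(\tilde A_J)\subset\tilde A_J$. The second coordinates are conditionally independent over $A$. Therefore
$$\tau(a\eta\eta')=0\quad\text{if }a\in A,\ \eta\in\tilde A_J,\ E_A(\eta)=0,\ \eta'\in\tilde A_{J'},\ J\cap J'=\emptyset.\tag{2.2}$$

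Call $\xi\in\tilde M$ *$J$-local* if it is a finite sum $\sum_k\xi_ku_k$ with $\xi_k\in\tilde A_J$. Call it *local* if it is $J$-local for some finite $J$, and *centered* if $E_M(\xi)=0$. The local elements form a weakly dense $*$-subalgebra. By Kaplansky's theorem, if $\|y\|\le1$, then $y-E_M(y)$ is an $L^2$-limit of centered local elements of norm at most 2.

Expanding in Fourier series and using (2.2) gives
$$\big\langle((1-P_{D_J})x)\,\xi,\ \xi y\big\rangle=0\qquad(x,y\in M,\ \xi\text{ centered and $J$-local}).\tag{2.3}$$

Finally, fix a nonzero real function $a_*\in L^\infty(X_0)$ with mean zero and $\|a_*\|\le1$. Let $a_i\in A$ be its copy at the site $i\in I$.

## 3. Noise-stable normalizers

Throughout this section, $B\subset M$ is a Cartan subalgebra **not unitarily conjugate to $A$**, with unitary normalizer $\mathcal N_M(B)$. Fix unitaries $b_m\in B$ as in (F1).

**Lemma 3.1.** *For all $t\in(0,1)$ and $\varepsilon>0$, there are a unitary $b\in B$ and a centered local $\xi\in\tilde M$ such that*
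$$\|\xi\|\le2,\qquad\|\alpha_t(b)-\xi\|_2\le\varepsilon .$$

*Proof.* Write $\alpha=\alpha_t$. It suffices to show that $\inf_{b\in\mathcal U(B)}\|\theta_t(b)\|_2=0$. Suppose the infimum is $c>0$. Then $\tau(\alpha(b)b^*)=\langle\theta_tb,b\rangle\ge c^2$ for all $b\in\mathcal U(B)$. Let $w$ be the element of least 2-norm in the closed convex hull of the elements $\alpha(b)b^*$. Then
$$\|w\|\le1,\qquad\tau(w)\ge c^2,\qquad\alpha(b)w=wb\quad(b\in B).$$

Let $v\in\mathcal N_M(B)$ and put $x=w^*\alpha(v)w-E_M(w^*\alpha(v)w)$. Then $bx=x\,v^*bv$ for $b\in B$. For a centered $J$-local $\xi$, (2.3) gives
$$|\langle b_m\xi,\xi\,v^*b_mv\rangle|\le\|P_{D_J}b_m\|_2\,\|\xi\|^2\longrightarrow0 .$$
Approximating $x$ in $L^2$ by such elements, we get $\|x\|_2^2=\langle b_mx,x\,v^*b_mv\rangle\to0$. Thus $x=0$. Since $B$ is regular,
$$w^*\alpha(M)w\subset M .$$

Put $\zeta_i=\alpha(a_i)-(1-t)a_i$. It is centered, so $\tau(w^*\alpha(a_i)w\zeta_i)=0$ for every $i$. Also $\|\zeta_i\|\le2$, and
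$$c_1:=\tau(\alpha(a_i)\zeta_i)=(1-(1-t)^2)\|a_*\|_2^2>0 .$$
Let $w'$ be a $J$-local contraction and choose $i\notin J$. Independence of the sites gives
$$\tau(w'^*\alpha(a_i)w'\zeta_i)=\sum_g\tau\big(|w'_g|^2\alpha(a_i)\zeta_{gi}\big)=c_1\sum_{g:\,gi=i}\|w'_g\|_2^2\ge c_1|\tau(w')|^2 .$$
Hence $c_1|\tau(w')|^2\le4\|w-w'\|_2$. Letting $w'\to w$ contradicts $\tau(w)\ge c^2$. ∎

A *family* is a countable tuple $x=(x_j)$ of elements of $\tilde M$ with $\|x\|_2^2:=\sum_j\|x_j\|_2^2<\infty$. Products and the maps $P_F,\alpha_t$ are applied entrywise, and inner products are summed over $j$. For a family in $M$, put $d_t(x)=\|\alpha_t(x)-x\|_2$.

Call $x$ *balanced* if $\sum_jx_j^*x_j\le1$ and $\sum_jx_jx_j^*\le1$. Then
$$\|xc\|_2\le\|c\|_2,\qquad\|cx\|_2\le\|c\|_2\qquad(c\in\tilde M).$$

If $\xi$ is as in Lemma 3.1, then $\|\xi\xi^*-1\|_2\le3\varepsilon$. So for balanced $x$ and $x'=(1-P_F)x$,
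$$\|x'\|_2^2=\langle x',x\rangle\le|\langle x'\xi,x\xi\rangle|+3\varepsilon\|x'\|_2.\tag{3.1}$$

**Lemma 3.2.** *For all $t\in(0,1)$ and $\varepsilon>0$, there is a finite $F\subset\Gamma$ such that $\|(1-P_F)y\|_2\le11\varepsilon$ for every balanced family $y$ in $B$ with $d_t(y)\le\varepsilon$.*

*Proof.* Take $b$ and a $J$-local $\xi$ from Lemma 3.1. Put $F=D_J$ and $y'=(1-P_F)y$.

Since $\alpha_t(y)$ commutes with $\alpha_t(b)$, we have $\|y\alpha_t(b)-\alpha_t(b)y\|_2\le2\varepsilon$. Since $y$ is balanced, $\|y\xi-\xi y\|_2\le4\varepsilon$. By (2.3),
$$|\langle y'\xi,y\xi\rangle|=|\langle y'\xi,y\xi-\xi y\rangle|\le8\varepsilon\|y'\|_2 .$$
Now apply (3.1). ∎

The next lemma says that noise moved to distant sites does not correlate with $\alpha_t(B)$.

**Lemma 3.3.** *Fix $t$, a centered local $\xi\in\tilde M$, a finite set $F\subset\Gamma$, and finite sets $F_n\uparrow\Gamma$. For each $n$, let $x^n$ be a balanced family in $M$, let $V^n=(V_j^n)_j$ be a tuple of unitaries of $M$, and let $z^n$ be a family in $\alpha_t(B)$ with $\|z^n\|_2\le1$. Then*
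$$\Big\langle P_F\Big(\big((1-P_{F_n})x^n\big)\,\xi\,(V^n)^*\Big),\ z^n\Big\rangle\longrightarrow0 .$$

*Proof.* Index all families by $\mathbb N$. By linearity we may assume that $F=\{f\}$ and $\xi=\eta u_k$, where $\eta\in\tilde A_J$, $\|\eta\|\le1$ and $E_A(\eta)=0$. It suffices to prove convergence along an arbitrary free ultrafilter $\omega$. We often suppress the index $n$.

*Step 1: Fourier coefficients.* The $j$-th entry of the left-hand family is $\zeta_ju_f$, where
$$\zeta_j=\sum_{h\notin F_n}w_{j,h}\,\sigma_h(\eta),\qquad w_{j,h}=x_{j,h}\,\sigma_f\big(\overline{V_{j,f^{-1}hk}}\big)\in A .$$
For $y\in M$ we have $E_A(yy^*)=\sum_h|y_h|^2$ and $E_A(y^*y)=\sum_h\sigma_{h^{-1}}(|y_h|^2)$. Put
$$R_j=\sum_h|w_{j,h}|,\qquad W_j=\sum_h\sigma_{h^{-1}}(|w_{j,h}|).$$
Since $V_j$ is unitary, the pointwise Cauchy–Schwarz inequality gives $R_j^2\le E_A(x_jx_j^*)$ and $W_j^2\le E_A(x_j^*x_j)$. For the second bound, note that $h^{-1}f=kl^{-1}$ when $l=f^{-1}hk$. Consequently
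$$\sum_j|\zeta_j|^2\le\sum_jR_j^2\le1,\qquad\sum_jW_j^2\le1.\tag{3.2}$$

*Step 2: summable correlations.* For $g\in\Gamma$ put
$$\rho_g^n=\sum_j\sigma_g(\zeta_j)\overline{\zeta_j}\in\tilde A .$$
By (3.2) this is a contraction. Let $\rho_g$ be its weak limit along $\omega$. We claim that
$$\sum_g\|\rho_g\|_1\le|D_J|.\tag{3.3}$$

Let $a\in\tilde A_{J'}$ be a contraction, with $J'$ finite. For large $n$, all $h\notin F_n$ satisfy $hJ\cap J'=\emptyset$. Consider the absolutely convergent expansion
$$\tau(a\rho^n_g)=\sum_j\sum_{h,h'\notin F_n}\tau\Big(a\,\overline{w_{j,h}}\,\sigma_g(w_{j,h'})\,\sigma_h(\bar\eta)\,\sigma_{gh'}(\eta)\Big).$$
By (2.2), for such $n$ a term vanishes unless $h^{-1}gh'\in D_J$. So
$$|\tau(a\rho_g^n)|\le\kappa_n(g):=\sum_j\ \sum_{h,h':\ h^{-1}gh'\in D_J}\tau\big(|w_{j,h}|\,\sigma_g(|w_{j,h'}|)\big).$$
Such elements $a$ are weakly dense in the unit ball of $\tilde A$. Hence $\|\rho_g\|_1\le\lim_\omega\kappa_n(g)$. Substituting $g=hlh'^{-1}$ and using (3.2), we find
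$$\sum_g\kappa_n(g)=\sum_{l\in D_J}\sum_j\tau\big(W_j\,\sigma_l(W_j)\big)\le|D_J| .$$
This proves (3.3).

*Step 3: no invariant component.* Let $\mathcal H$ be the Hilbert space ultrapower of $L^2(\tilde M)\otimes\ell^2\mathbb N$. The group $\mathcal U(B)$ acts unitarily on $\mathcal H$ by $\pi(b)=\operatorname{Ad}\alpha_t(b)$. Put $\boldsymbol\zeta=(\zeta^nu_f)_n$ and $\boldsymbol z=(z^n)_n$. The vector $\boldsymbol z$ is invariant because $B$ is abelian.

For $c=\alpha_t(b)$ and $c'=u_fcu_f^*$, we have
$$\langle\pi(b)\boldsymbol\zeta,\boldsymbol\zeta\rangle=\lim_\omega\langle c\zeta^n,\zeta^nc'\rangle=\sum_g\tau\big(c_g\overline{c'_g}\,\rho_g\big).$$
The limit and the sum may be interchanged because $\sum_g\|c_g\|_2\|c'_g\|_2\le1$. Thus, for every finite $L\subset\Gamma$,
$$|\langle\pi(b)\boldsymbol\zeta,\boldsymbol\zeta\rangle|\le\sum_{g\in L}\|E_A(bu_g^*)\|_2+\sum_{g\notin L}\|\rho_g\|_1 .$$
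Apply this with $b^*b_m$ in place of $b$. By (F1) and (3.3), $\langle\pi(b_m)\boldsymbol\zeta,\pi(b)\boldsymbol\zeta\rangle\to0$ for every $b\in\mathcal U(B)$. Hence $\pi(b_m)\boldsymbol\zeta\to0$ weakly. Therefore $\langle\boldsymbol\zeta,\boldsymbol z\rangle=\lim_m\langle\pi(b_m)\boldsymbol\zeta,\boldsymbol z\rangle=0$. ∎

**Proposition 3.4.** *For all $t\in(0,1)$ and $\varepsilon>0$, there is a finite $F\subset\Gamma$ with the following property. If $x$ is a balanced family with entries in $\{\beta V:\beta\in B,\ V\in\mathcal N_M(B)\}$ and $d_t(x)\le\varepsilon$, then*
$$\|(1-P_F)x\|_2\le124\,\varepsilon .$$

*Proof.* Take $b,\xi$ from Lemma 3.1. Choose $s\le t$ with $d_s(b)\le\varepsilon$. Let $F_0$ be given by Lemma 3.2 for the parameters $(s,5\varepsilon)$. None of these choices depends on $x$.

Let $x$ be as in the statement. Absorbing phases into the normalizers, write $x_j=\beta_jV_j$ with $\beta_j=|x_j^*|\in B$ and $V_j\in\mathcal N_M(B)$. Put
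$$c_j=V_jbV_j^*\in\mathcal U(B),\qquad y_j=x_jbV_j^*=c_j\beta_j .$$
Then $y$ is a balanced family in $B$.

Let $r\le t$. The Araki–Yamagami inequality $\big\||S|-|T|\big\|_2\le\sqrt2\,\|S-T\|_2$ gives $d_r(\beta_j)\le\sqrt2\,d_r(x_j)$. Since $x_jb=c_jx_j$ and $\beta_j=x_jV_j^*$,
$$\|\alpha_r(y_j)-\alpha_r(x_j)\alpha_r(b)V_j^*\|_2=\|\alpha_r(\beta_j)-\alpha_r(x_j)V_j^*\|_2\le(1+\sqrt2)\,d_r(x_j).$$
Replacing $\alpha_r(x_j)$ by $x_j$ costs a further $d_r(x_j)$. Hence
$$\|\alpha_r(y)-x\,\alpha_r(b)V^*\|_2\le4\varepsilon\qquad(r\le t).\tag{3.4}$$

Taking $r=s$ gives $d_s(y)\le5\varepsilon$, so $\|(1-P_{F_0})y\|_2\le55\varepsilon$. Now take $r=t$ and put $z=\alpha_t(y)$. Since $\alpha_t$ commutes with $P_{F_0}$,
$$\|P_{F_0}z-x\xi V^*\|_2\le55\varepsilon+4\varepsilon+\varepsilon=60\varepsilon .$$
For any finite $F$, put $x'=(1-P_F)x$. We have $\langle x'\xi,x\xi\rangle=\langle x'\xi V^*,x\xi V^*\rangle$ and $\|x'\xi V^*\|_2\le2\|x'\|_2$. So (3.1) yields
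$$\|x'\|_2^2\le\big|\langle P_{F_0}(x'\xi V^*),z\rangle\big|+123\,\varepsilon\|x'\|_2.\tag{3.5}$$

If the proposition failed, there would be finite sets $F_n\uparrow\Gamma$ and families $x^n$ as in the statement with $\|(1-P_{F_n})x^n\|_2>124\varepsilon$. By (3.5), the corresponding inner products would have absolute value at least $124\varepsilon^2$. This contradicts Lemma 3.3. ∎

## 4. Embeddings cannot confine infinitely many group elements

**Lemma 4.1.** *Let $N=\mathcal A\rtimes G$ be a tracial crossed product with $\mathcal A$ abelian. Let $\Delta:M\to N$ be a nonzero normal $*$-homomorphism, not necessarily unital. There is $\varepsilon_1>0$ such that, for every finite $F\subset G$, the set*
$$S=\{g\in\Gamma:\|(1-P_F)\Delta(u_g)\|_2\le\varepsilon_1\}$$
*is finite.*

*Proof.* Put $w_g=\Delta(u_g)$. Fix $i\in I$, and set $\kappa=\|\Delta(a_i)\|_2$ and $\varepsilon_1=\kappa/8$. Since $M$ is a factor, $\kappa>0$.

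Suppose that $S$ contains distinct elements $g_1,g_2,\dots$. In a tracial ultrapower $N^\omega$, put
$$w=(w_{g_n})_n,\qquad y=w\Delta(a_i)w^*=(\Delta(a_{g_ni}))_n .$$
Let $N_1\subset N^\omega$ be the von Neumann algebra generated by $\mathcal A^\omega$ and the canonical unitaries of $G$. It contains $N$ and the bounded sequence $(P_Fw_{g_n})_n$. So the contraction $w_0=E_{N_1}(w)$ satisfies $\|w-w_0\|_2\le\varepsilon_1$, and $\|y-w_0\Delta(a_i)w_0^*\|_2\le2\varepsilon_1$.

By Kaplansky's theorem there is a contraction $y'=\sum_{f\in L}y'_fu_f$, with $L\subset G$ finite and $y'_f\in\mathcal A^\omega$, such that $\|y-y'\|_2\le3\varepsilon_1$. For $g\in S$ we get $\|w_gy-(P_Fw_g)y'\|_2\le4\varepsilon_1=\kappa/2$. Since $\|w_gy\|_2=\kappa$,
$$|\langle(P_Fw_g)y',w_gy\rangle|\ge\kappa^2/2\qquad(g\in S).\tag{4.1}$$

The subgroup
$$\Sigma=\{g\in\Gamma:gg_ni=g_ni\text{ for $\omega$-almost all }n\}$$
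has order at most $|\operatorname{Stab}(i)|$, because each finite subset of $\Sigma$ lies in a conjugate of that stabilizer. The sites $g_ni$ leave every finite subset of $I$. So for $g\notin\Sigma$, the products $a_{g_ni}a_{gg_ni}$ tend weakly to zero along $\omega$. By normality of $\Delta$,
$$E_N(y^*w_gy)=\lim_{\omega}\Delta(a_{g_ni}a_{gg_ni})w_g=0\qquad(g\notin\Sigma),$$
where the limit is weak.

Choose an infinite $S'\subset S$ whose elements lie in distinct left cosets of $\Sigma$. The subspaces $w_gyN$, for $g\in S'$, are then pairwise orthogonal. Since $\mathcal A^\omega$ is abelian,
$$(P_Fw_g)y'=\sum_{h\in F,\,f\in L}\sigma_h(y'_f)\,n_{g,h,f},\qquad n_{g,h,f}=(w_g)_h\,u_{hf}\in N,$$
and each $n_{g,h,f}$ is a contraction. Therefore
$$\langle(P_Fw_g)y',w_gy\rangle=\sum_{h\in F,\,f\in L}\big\langle\sigma_h(y'_f),\ w_gy\,n_{g,h,f}^*\big\rangle .$$
For fixed $h$ and $f$, the vectors $w_gy\,n_{g,h,f}^*$, $g\in S'$, are bounded and pairwise orthogonal. So this finite sum tends to zero as $g\to\infty$ in $S'$, contradicting (4.1). ∎

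## 5. Uniqueness of the decomposition

**Theorem 5.1.** *In the setting of Section 2, let $p\in A$ be a nonzero projection. Suppose that $pMp=C\rtimes\Lambda$ is a group measure space decomposition in which $C$ is not unitarily conjugate to $Ap$. Then $\Gamma$ has the Haagerup property and property (S).*

### Step 1: the comultiplication

Let $v_s$, $s\in\Lambda$, be the canonical unitaries of $pMp$. Choose partial isometries $e_1=p,e_2,\dots,e_m\in M$ such that $e_k^*e_k\in C$ and the projections $q_k=e_ke_k^*$ sum to 1. Then
$$B=\sum_ke_kCe_k^*$$
is a Cartan subalgebra of $M$ with $Bp=C$.

This algebra is not unitarily conjugate to $A$. Indeed, suppose $uBu^*=A$. By ergodicity we could multiply $u$ by a normalizer of $A$ to arrange $upu^*=p$, and then $uCu^*=Ap$. Thus Section 3 applies to $B$.

Let $\Delta_0:pMp\to pMp\,\bar\otimes\,L\Lambda$ be the homomorphism $\Delta_0(cv_s)=cv_s\otimes v_s$. Define
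$$\Delta(x)=\sum_{k,l}(e_k\otimes p)\,\Delta_0(e_k^*xe_l)\,(e_l^*\otimes p).$$
This is a normal $*$-homomorphism from $M$ into
$$N=M\bar\otimes M=(A\bar\otimes A)\rtimes(\Gamma\times\Gamma),$$
with $\Delta(1)=q:=1\otimes p$.

Let $H_s$ be the $L^2$-closure of $\sum_{k,l}e_kCv_se_l^*$, so that $L^2(M)=\bigoplus_sH_s$. If $x^{(s)}$ denotes the component of $x\in M$ in $H_s$, then
$$\Delta(x)=\sum_sx^{(s)}\otimes v_s .$$
In a II₁ factor, a partial isometry normalizing a Cartan subalgebra extends to a unitary normalizer. Hence all the elements $v_s$ and $q_kx^{(s)}q_l$ have the form $\beta V$ required in Proposition 3.4.

Put $w_g=\Delta(u_g)$, $\alpha_t^{1}=\alpha_t\otimes\mathrm{id}$ and $\alpha_t^{2}=\mathrm{id}\otimes\alpha_t$. Define
$$\mathcal E_t(g)^2=\sum_{j=1}^2\|\alpha_t^{j}(w_g)-w_g\|_2^2 .$$
For each $g$, $\mathcal E_t(g)\to0$ as $t\to0$. By orthogonality,
$$\mathcal E_t(g)^2=\tau(p)\sum_sd_t(u_g^{(s)})^2+\sum_s\|u_g^{(s)}\|_2^2\,d_t(v_s)^2.\tag{5.1}$$

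### Step 2: only finitely many group elements are noise-stable

*Claim. There are $\varepsilon_0,t_0>0$ such that $\{g:\mathcal E_t(g)\le\varepsilon_0\}$ is finite for every $0<t\le t_0$.*

Take $\varepsilon_1$ from Lemma 4.1, and put
$$\varepsilon=\frac{\varepsilon_1}{124(m^2+1)},\qquad\varepsilon_0=\frac{\varepsilon\sqrt{\tau(p)}}3 .$$
Choose $t_0$ with $d_{t_0}(q_k)\le\varepsilon/3$ for all $k$. Fix $t\le t_0$, and let $F$ be given by Proposition 3.4 for $(t,\varepsilon)$.

Suppose that $\mathcal E_t(g)\le\varepsilon_0$. Applying $\mathrm{id}\otimes\tau$ to $w_g^*w_g=w_gw_g^*=q$ shows that $(u_g^{(s)})_s$ is balanced. By (5.1), each of the $m^2+1$ families
$$(q_ku_g^{(s)}q_l)_s\quad(1\le k,l\le m),\qquad\big(\|u_g^{(s)}\|_2\,v_s\big)_s$$
is balanced and has $d_t\le\varepsilon$. Proposition 3.4 gives
$$\|((1-P_F)\otimes1)w_g\|_2\le124m^2\varepsilon,\qquad\|(1\otimes(1-P_F))w_g\|_2\le124\varepsilon .$$
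Hence $\|(1-P_{F\times F})w_g\|_2\le\varepsilon_1$. Lemma 4.1 proves the claim.

Enumerate $\Gamma=\{g_1=e,g_2,\dots\}$, and choose $0<t_n\le t_0$ such that
$$\mathcal E_{t_n}(g_i)\le2^{-n}\varepsilon_0/10\qquad(i\le n).\tag{5.2}$$

### Step 3: the Haagerup property

The elements $\hat w_g=w_g+1-q$ form a unitary representation of $\Gamma$. The function
$$\psi_n(g)=\sum_{j=1}^2\|\alpha_{t_n}^{j}(\hat w_g)\hat w_g^*-1\|_2^2$$
is the squared norm of a coboundary, so it is conditionally negative definite. Moreover,
$$|\psi_n(g)^{1/2}-\mathcal E_{t_n}(g)|\le\mathcal E_{t_n}(e).$$
By (5.2), $\psi=\sum_n\psi_n$ is finite everywhere. By Step 2, each $\psi_n$ is at least $\varepsilon_0^2/4$ outside a finite set. Hence $\psi$ is proper, and $\Gamma$ has the Haagerup property.

### Step 4: weak containment in the regular representation

Fix $t$, and put
$$K=L^2(\tilde M)\ominus L^2(M),\qquad\mathcal K_t=(K\otimes L^2(M))\oplus(L^2(M)\otimes K).$$
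Then $\mathcal K_t$ is an $N$-bimodule.

*Claim. The representation $\pi_t(g)\xi=w_g\xi w_g^*$ on $q\mathcal K_tq$ is weakly contained in the regular representation of $\Gamma$.*

The argument is a standard one (compare [CI, IPV]). Call a bimodule *weakly coarse* if it is weakly contained in the coarse bimodule. Connes fusion preserves weak containment. In particular, a fusion over an amenable algebra is weakly coarse. Conjugation by the $u_g$ on the coarse $M$-bimodule is a multiple of the regular representation. So it suffices to show that $q\mathcal K_tq$ is a weakly coarse $\Delta(M)$-bimodule.

For finite $J\subset I$, let $L_J$ be the closed span of the elements $a\big(\prod_{i\in J}\eta_i\big)u_g$, where $a\in A$, $g\in\Gamma$, $\eta_i\in\tilde A_{\{i\}}$ and $E_A(\eta_i)=0$. By (2.2), $K=\bigoplus_{J\neq\emptyset}L_J$. Also $u_gL_J=L_{gJ}$.

Let $\Gamma_J$ be the setwise stabilizer of a nonempty $J$. It is finite, so $Q_J=A\rtimes\Gamma_J$ is amenable. Summing over representatives of the $\Gamma$-orbits,
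$$K\cong\bigoplus_JL^2(M)\otimes_{Q_J}L_J .$$
The algebra $Q_J\bar\otimes M$ is amenable relative to $1\otimes M$, and $M\bar\otimes Q_J$ is amenable relative to $M\otimes1$. Hence $\mathcal K_t$ is weakly contained in a direct sum of bimodules of the forms
$$L^2(N)\otimes_{1\otimes M}\mathcal L\qquad\text{and}\qquad L^2(N)\otimes_{M\otimes1}\mathcal L .$$
It therefore suffices to show that $qL^2(N)=L^2(M)\otimes L^2(pM)$ is weakly coarse in the following two senses.

*As a $\Delta(M)$–$(1\otimes M)$-bimodule.* Define a unitary on $L^2(M)\otimes\ell^2\Lambda$ by $\xi\otimes\delta_r\mapsto\xi\otimes\delta_{sr}$ for $\xi\in H_s$. It intertwines $x\otimes1$ with $\Delta(x)$, and it commutes with the right action of $L\Lambda$. So $L^2(M)\otimes\ell^2\Lambda$ is the coarse $\Delta(M)$–$L\Lambda$-bimodule. Now take the fusion over $L\Lambda$ with $L^2(pM)$.

*As a $\Delta(M)$–$(M\otimes1)$-bimodule.* The left $L\Lambda$-module $L^2(pM)$ embeds in a multiple of $\ell^2\Lambda$. So it suffices to consider $L^2(M)\otimes\ell^2\Lambda$. This bimodule is generated by the vectors $1\otimes\delta_s$, and
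$$\langle\Delta(x)(1\otimes\delta_s)(y\otimes1),1\otimes\delta_s\rangle=\tau(x^{(e)}y).$$
The map $x\mapsto x^{(e)}$ is the conditional expectation onto the type I algebra $Q=\sum_{k,l}e_kCe_l^*$. So each of these vectors generates a copy of $L^2(M)\otimes_QL^2(M)$, which is weakly coarse.

This proves the claim.

### Step 5: property (S)

For $x\in N$, put
$$\partial_t(x)=\big(\alpha_t^{j}(x)-E_N(\alpha_t^{j}(x))\big)_{j=1,2}\in\mathcal K_t .$$
The proof of (2.1) applies to $\theta_t\otimes1$ and $1\otimes\theta_t$. Thus
$$\mathcal E_t(k)/\sqrt2\le\|\partial_t(w_k)\|\le\mathcal E_t(k).$$
The projection $1-E_N$ is $N$-bimodular, and the $\alpha_t^j$ are homomorphisms. Hence
$$\|\partial_t(w_{gkh})-w_g\partial_t(w_k)w_h\|\le\mathcal E_t(g)+\mathcal E_t(h).\tag{5.3}$$
Define $\eta_t(k)=q\,\partial_t(w_k)\,w_k^*\in q\mathcal K_tq$. From (5.3), and from its special case $g=h=e$, we obtain
$$\|\eta_t(gkh)-\pi_t(g)\eta_t(k)\|\le\mathcal E_t(g)+\mathcal E_t(h),$$
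$$\mathcal E_t(k)/\sqrt2-2\mathcal E_t(e)\le\|\eta_t(k)\|\le\mathcal E_t(k).$$

Put $\pi=\bigoplus_n\pi_{t_n}$ and $c(k)=\bigoplus_n\eta_{t_n}(k)$. By (5.2), $c$ is well defined, and
$$\sup_k\|c(gkh)-\pi(g)c(k)\|^2\le\sum_n\big(\mathcal E_{t_n}(g)+\mathcal E_{t_n}(h)\big)^2<\infty .$$
By Step 2, for each $n$ we have $\|\eta_{t_n}(k)\|\ge\varepsilon_0/2$ outside a finite set. Hence $c$ is proper. By Step 4 and (F2), $\Gamma$ has property (S). This proves Theorem 5.1. ∎

### Proof of Theorem A

The action on $Z\times X_0^\Gamma$ is free and ergodic, because the Bernoulli shift is free and mixing.

Put $\Gamma'=\Gamma\times\mathbb Z/n$. The inclusion $A\otimes D_n\subset M\otimes M_n(\mathbb C)$ is the Cartan inclusion of the free ergodic action
$$\Gamma'\curvearrowright(Z\times\mathbb Z/n)\times X_0^I,\qquad I=\Gamma .$$
Here $\Gamma'$ acts on $I$ with finite stabilizers, so we are in the setting of Section 2.

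Suppose the conclusion fails. By Theorem 5.1, $\Gamma'$ has the Haagerup property and property (S), and so does its subgroup $\Gamma$. Since $\Gamma\in\mathcal C$, it must be weakly amenable. Then $\Gamma'$ is non-amenable, weakly amenable and bi-exact. By (F3), the Cartan subalgebra $B$ of Step 1 is unitarily conjugate to $A\otimes D_n$. This contradicts Step 1. ∎

## 6. Proof of Theorem C

### The groups belong to $\mathcal C$

A group containing an infinite subgroup with relative property (T) does not have the Haagerup property.

Now let $\nu$ witness property (S) for a group. If $k_n\to\infty$ in a subgroup $H$, then the measures $\nu(k_n)$ are asymptotically invariant under the centralizer of $H$. So that centralizer is amenable. If $\mathfrak m$ is an atomless conjugation-invariant mean, then $f\mapsto\mathfrak m\big(k\mapsto\int f\,d\nu(k)\big)$ is a left-invariant mean. Thus property (S) fails for groups containing an infinite subgroup with non-amenable centralizer, and for non-amenable inner amenable groups.

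Amenability and the Haagerup property are measure equivalence invariants (see [Fu]). Sako [Sa] proved the same for bi-exactness. Here is a short proof for property (S), without exactness.

Let $\Omega$ be a measure equivalence coupling of $\Gamma$ and $\Lambda$, and let $\nu$ witness (S) for $\Lambda$. Choose a $\Lambda$-fundamental domain $T$, normalized to have measure 1, and a $\Gamma$-equivariant measurable map $\rho:\Omega\to\Gamma$. For $x\in T$, write $g^{-1}x=\beta(g,x)x_g$ with $\beta(g,x)\in\Lambda$ and $x_g\in T$. The map $x\mapsto x_g$ preserves the measure, and
$$\beta(gkh,x)=\beta(g,x)\,\beta(k,x_g)\,\beta(h,x_{gk}).$$
The laws of the two outer factors do not depend on $k$. The middle factor tends to infinity in measure as $k\to\infty$, since the measure of $T\cap ksT$ tends to zero for each $s\in\Lambda$. Hence
$$\int_T\big\|\nu(\beta(gkh,x))-\beta(g,x)\,\nu(\beta(k,x_g))\big\|_1\,dx\longrightarrow0 .$$
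Since $\beta(g,x)^{-1}x=gx_g$, it follows that
$$\nu'(k)=\int_T\sum_{s\in\Lambda}\nu(\beta(k,x))(s)\,\delta_{\rho(s^{-1}x)}\,dx$$
witnesses (S) for $\Gamma$.

Therefore all the groups in Theorem C lie in $\mathcal C$.

### Cocycle superrigidity

For these groups, every cocycle of a Bernoulli shift with values in a countable group or in $\mathbb T$ is cohomologous to a homomorphism.

In case (a), this is Popa's theorem [Po3, Theorem 0.1; Po4, Theorem 1.1].

In case (b), we use Bowen and Tucker-Drob's property of *Bernoulli $\mathscr U_{\rm fin}$-superrigidity*, which implies the statement above for the base $[0,1]$. They prove that it is a measure equivalence invariant [BT]. As recorded in the introduction of [BT], it holds for the three types of non-amenable groups in (b), by [Po3, Po4, TD]. Untwisting descends from the base $[0,1]$ to any base $X_0$, because $(X_0\times[0,1])^\Gamma\to X_0^\Gamma$ is a weakly mixing extension [Po3, Theorem 3.1].

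### Conjugacy

Assume that $\Gamma$ has no nontrivial finite normal subgroup, and let $\Theta$ be as in Theorem C. The deduction from cocycle superrigidity is standard [Po3]; we include it.

After a unitary conjugation, $p=1_U\in L^\infty(X)$. By Theorem A we may also assume that $\Theta(L^\infty(Y))=L^\infty(U)$. Identify $Y$ with $U$. The $\Lambda$-orbits are then the intersections of the $\Gamma$-orbits with $U$. We ignore null sets.

Choose a measurable map $r:X\to U$ with $r(x)\in\Gamma x$. The equation $r(gx)=c(g,x)r(x)$ defines a cocycle $c:\Gamma\times X\to\Lambda$. Untwisting it gives a homomorphism $\gamma:\Gamma\to\Lambda$ and a measurable map $\varphi:X\to U$ with
$$\varphi(x)\in\Gamma x,\qquad\varphi(gx)=\gamma(g)\varphi(x).$$

By freeness, the fibers of $\varphi$ are the orbits of $\ker\gamma$. The map $\varphi$ is piecewise given by elements of $\Gamma$, so it is injective on a set of positive measure. The translates of that set under $\ker\gamma$ are disjoint. Hence $\ker\gamma$ is finite, and therefore trivial.

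Thus $\varphi$ is injective and measure preserving. It follows that $U=X$, so $p=1$, and that $\varphi$ belongs to the full group of the $\Gamma$-action. By freeness, $\gamma$ is onto. Put $\delta=\gamma^{-1}$.

After conjugating by the unitary implementing $\varphi$, we have $\Theta(v_{\gamma(g)})=c_gu_g$ for a cocycle $(c_g)$ of unitaries in $L^\infty(X)$. This cocycle is cohomologous to a character. A final conjugation by a unitary of $L^\infty(X)$ gives the stated form of $\Theta$.

### Necessity

Let $K\lhd\Gamma$ be finite, of order $n>1$. The orbit relation of $\Gamma\curvearrowright X$ is the $n$-fold amplification of that of the free action $\Gamma/K\curvearrowright X/K$. So the Bernoulli shift is orbit equivalent to the free ergodic action
$$(\Gamma/K)\times\mathbb Z/n\ \curvearrowright\ (X/K)\times\mathbb Z/n .$$
This action is not weakly mixing, so it is not conjugate to the Bernoulli shift. ∎

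## References

[Bo] R. Boutonnet, *W\*-superrigidity of mixing Gaussian actions of rigid groups*, Adv. Math. 244 (2013).

[BIP] R. Boutonnet, A. Ioana, J. Peterson, *Properly proximal groups and their von Neumann algebras*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[BT] L. Bowen, R. Tucker-Drob, *Superrigidity, measure equivalence, and weak Pinsker entropy*, arXiv:1805.03552.

[BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, AMS, 2008.

[CI] I. Chifan, A. Ioana, *Ergodic subequivalence relations induced by a Bernoulli action*, Geom. Funct. Anal. 20 (2010).

[CP] I. Chifan, J. Peterson, *Some unique group-measure space decomposition results*, Duke Math. J. 162 (2013).

[CS] I. Chifan, T. Sinclair, *On the structural theory of II₁ factors of negatively curved groups*, Ann. Sci. Éc. Norm. Supér. 46 (2013).

[CSV] Y. Cornulier, Y. Stalder, A. Valette, *Proper actions of wreath products and generalizations*, Trans. Amer. Math. Soc. 364 (2012).

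[Di] C. Ding, *First ℓ²-Betti numbers and proper proximality*, arXiv:2211.05951.

[Dr] D. Drimbe, *W\*-superrigidity for coinduced actions*, arXiv:1711.04943.

[Fu] A. Furman, *A survey of measured group theory*, arXiv:0901.0678.

[Io1] A. Ioana, *W\*-superrigidity for Bernoulli actions of property (T) groups*, J. Amer. Math. Soc. 24 (2011).

[Io2] A. Ioana, *Rigidity results for wreath product II₁ factors*, J. Funct. Anal. 252 (2007).

[Io3] A. Ioana, *Cartan subalgebras of amalgamated free product II₁ factors*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[IPV] A. Ioana, S. Popa, S. Vaes, *A class of superrigid group von Neumann algebras*, Ann. of Math. 178 (2013).

[Oz] N. Ozawa, *Examples of groups which are not weakly amenable*, Kyoto J. Math. 52 (2012).

[Pe] J. Peterson, *Examples of group actions which are virtually W\*-superrigid*, arXiv:1002.1745.

[Po1] S. Popa, *On a class of type II₁ factors with Betti numbers invariants*, Ann. of Math. 163 (2006).

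[Po2] S. Popa, *Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups, I and II*, Invent. Math. 165 (2006).

[Po3] S. Popa, *Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups*, Invent. Math. 170 (2007).

[Po4] S. Popa, *On the superrigidity of malleable actions with spectral gap*, J. Amer. Math. Soc. 21 (2008).

[Po5] S. Popa, *Some open problems in W\*-rigidity*, problem list, Paris, June 2013.

[PV1] S. Popa, S. Vaes, *Group measure space decomposition of II₁ factors and W\*-superrigidity*, Invent. Math. 182 (2010).

[PV2] S. Popa, S. Vaes, *Unique Cartan decomposition for II₁ factors arising from arbitrary actions of free groups*, Acta Math. 212 (2014).

[PV3] S. Popa, S. Vaes, *Unique Cartan decomposition for II₁ factors arising from arbitrary actions of hyperbolic groups*, J. Reine Angew. Math. 694 (2014); arXiv:1201.2824.

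[Sa] H. Sako, *The class 𝒮 as an ME invariant*, Int. Math. Res. Not. (2009).

[TD] R. Tucker-Drob, *Invariant means and the structure of inner amenable groups*, Duke Math. J. 169 (2020).

[Va] S. Vaes, *One-cohomology and the uniqueness of the group measure space decomposition of a II₁ factor*, Math. Ann. 355 (2013).
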